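\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}

\newcommand{\K}{\mathbb K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
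\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Ret}{\mathrm{Ret}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Murphy's law for deformation maps]{Murphy's law for deformation maps, Lie algebras and commuting matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we determine which singularities occur in the deformation theory of Lie algebras and of operators on them. Every finite-dimensional positively graded differential graded Lie algebra embeds in the controlling algebra of a modified $r$-matrix, injectively on cohomology and with the same Kuranishi space. Up to smooth factors, every singularity occurs for homomorphisms, crossed homomorphisms, modified $r$-matrices, Rota-Baxter operators of any weight, Reynolds operators and deformation maps of matched pairs. The Kuranishi spaces of Lie algebras are exactly the germs of schemes of finite type over $\Q$. In particular, every Artinian local algebra defined over a number field is the Kuranishi ring of a rigid Lie algebra. Finally, we prove Murphy's law for homomorphisms from abelian Lie algebras to $\gl_n$ and for Hilbert schemes of points on affine spaces, where Jelisiejew had obtained it up to retraction.
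\end{abstract}

\renewcommand{\thefootnote}{}
\footnotetext{2020 Mathematics Subject Classification. 17B38, 17B56, 14B12, 14C05}

\keywords{deformation map, controlling algebra, modified $r$-matrix, Rota-Baxter operator, rigid Lie algebra, Murphy's law, Hilbert scheme of points}

\maketitle

\tableofcontents

\section{Introduction}

Nijenhuis and Richardson \cite{NR1,NR2} described the deformations of a Lie bracket as the solutions of a Maurer-Cartan equation. Infinitesimal deformations and obstructions lie in cohomology groups, and the solutions are parametrized, up to equivalence, by a germ of a scheme called the Kuranishi space. There is now a similar description for many operators on Lie algebras, for example for $\cO$-operators \cite{TBGS}. Jiang, Sheng and Tang \cite{JST} showed that modified $r$-matrices \cite{STS}, crossed homomorphisms, derivations, homomorphisms, relative and twisted Rota-Baxter operators, Reynolds operators and deformation maps of matched pairs \cite{AM} are all deformation maps of quasi-twilled Lie algebras. They attached a controlling algebra and a cohomology to every such map. Minimal models and simultaneous deformations have since been studied in \cite{CWZ,Ya}.

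The purpose of a controlling algebra is to tell us what the space of solutions looks like. Sometimes it imposes strong restrictions. Goldman and Millson \cite{GM} used formality to show that representation varieties of compact K\"ahler manifolds have quadratic singularities at unitary representations. At the other extreme, a moduli problem satisfies {\em Murphy's law} in the sense of Vakil \cite{Va} if every singularity occurs in it up to smooth factors. This holds for configurations of points and lines \cite{Mn}, for representations of Artin groups \cite{KM} and for surfaces of general type \cite{Va}.

For Lie algebras, the literature contains particular pathologies. Richardson \cite{Ri} found rigid Lie algebras with $H^2(\g,\g)\neq0$, so the scheme $\cL_n$ of Lie brackets need not be reduced. Rigid Lie algebras and the local rings of $\cL_n$ were studied further by Carles \cite{Ca} and by Carles and Petit \cite{CP}. Goze and Ancochea \cite{GA} found a rigid Lie algebra with nonrational structure constants. The most classical deformation maps are the homomorphisms $\K^d\to\gl_n$, that is, tuples of commuting matrices. Their singularities include those of the Hilbert scheme of points $\Hilb_n(\bA^d)$, a case which was left open in \cite{Va}. Erman \cite{Er} proved Murphy's law for the loci of homogeneous ideals, and Jelisiejew \cite{Je} proved it for the Hilbert scheme itself up to retraction.

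We prove three universality theorems. First, Murphy's law holds for every kind of operator in \cite{JST} whose defining equation is not linear (Corollaries \ref{cor:I}, \ref{cor:II} and \ref{cor:Rey}). For homomorphisms and modified $r$-matrices we prove more. Their controlling algebras contain any prescribed positively graded differential graded Lie algebra of finite dimension, injectively on cohomology and with the same Kuranishi space (Theorems \ref{thm:hom} and \ref{thm:mod}). Second, every affine scheme of finite type over $\Q$ parametrizes, without repetition, the orbits in an open subset of some $\cL_n$ (Theorem \ref{thm:Lie}). This gives the exact list of Kuranishi spaces of Lie algebras, and shows that every number field is the smallest field of definition of a rigid Lie algebra. Third, Murphy's law holds, with no retraction, for commuting matrices and for Hilbert schemes of points (Theorem \ref{thm:Hilb}). We know of no earlier proof of any of these statements.

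Several ingredients are borrowed. Equations are encoded by points and lines following von Staudt, as in \cite{Mn,KM}. The reduction of deformations of a Lie algebra to deformations invariant under a torus is an idea of Carles, see \cite{CP}. Truncated homogeneous coordinate rings were used in \cite{Er}. Deformations of negative degree were removed by adding variables in \cite{Je}, and local algebras without such deformations go back to Iarrobino and Emsalem \cite{IE}. To avoid the retraction, we truncate in degree three, so that deformations of positive degree satisfy no equations, and we add the new variables by an inhomogeneous gluing.

The Lie algebras which carry our modified $r$-matrices and Rota-Baxter operators depend on the singularity and are not semisimple. We do not decide whether Murphy's law holds for such operators on $\fsl_n$. The number of commuting matrices also depends on the singularity, whereas the result of \cite{Je} holds on $\bA^{16}$.

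Section \ref{sec:pre} contains the definitions and a criterion for comparing singularities. Sections \ref{sec:I} and \ref{sec:II} treat deformation maps of type I and of type II. Section \ref{sec:Lie} treats Lie brackets, and Section \ref{sec:Hilb} treats commuting matrices and Hilbert schemes.

\section{Singularities of deformation problems}\label{sec:pre}

In this section, we fix the terminology and give the criterion which is used in the rest of the paper.

The field $\K$ is algebraically closed of characteristic zero. Lie algebras are finite-dimensional. Schemes are of finite type and need not be reduced. The letter $\Lambda$ denotes a finite-dimensional commutative local $\K$-algebra with maximal ideal $\fm_\Lambda$. A {\bf small extension} is a surjection $\Lambda'\to\Lambda$ with one-dimensional kernel $\K\eps$. For a $\K$-scheme $X$ with a base point $x\in X(\K)$, we write $\widehat X(\Lambda)$ for the set of $\Lambda$-points which reduce to $x$. A morphism $P\to Q$ of functors of $\Lambda$ is {\bf smooth} if $P(\Lambda')\to P(\Lambda)\times_{Q(\Lambda)}Q(\Lambda')$ is onto for every small extension. A morphism $\widehat X\to\widehat Y$ is smooth if and only if $\widehat\cO_{X,x}$ is a power series ring over $\widehat\cO_{Y,y}$ \cite{Sch}.

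\begin{defi}
Two pointed schemes are {\bf smoothly equivalent} if their completed local rings become isomorphic after finitely many power series variables are adjoined to each. A class of schemes satisfies {\bf Murphy's law over $\K$} if every pointed $\K$-scheme is smoothly equivalent to a member of the class at some point. It satisfies {\bf Murphy's law over $\Q$} if this holds for all $(X_\K,x)$, where $X$ is a $\Q$-scheme and $x\in X(\K)$.
\end{defi}

For schemes defined over $\Q$, such as $\cL_n$, the second property is the most that can hold.

\begin{defi}
A {\bf deformation problem} consists of a polynomial map $F:C^1\to C^2$ between finite-dimensional vector spaces, a point $o$ of the scheme $\cM=F^{-1}(0)$, a Lie algebra $C^0$, and a functorial action of $\exp(C^0\otimes\fm_\Lambda)$ on $\widehat\cM(\Lambda)$. We require that
$$e^{\eps\xi}\cdot m=m+\eps\, d^0\xi,\qquad \xi\in C^0,\ m\in\widehat\cM(\Lambda'),$$
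for every small extension, where $d^0:C^0\to C^1$ is a fixed linear map. We denote the differential of $F$ at $o$ by $d^1$. The {\bf Kuranishi ring} is the hull of the functor of orbits \cite{Sch}. That is, it is the complete local ring whose functor of points maps to the functor of orbits smoothly, and bijectively on tangent spaces.
\end{defi}

\begin{ex}\label{ex:D}
We recall the setting of \cite{JST}. A {\bf quasi-twilled Lie algebra} is a Lie algebra $\cG=\g\oplus\h$ in which $\h$ is a subalgebra. A linear map $D:\g\to\h$ is a {\bf deformation map of type I} if its graph $\Gr(D)$ is a subalgebra. A linear map $B:\h\to\g$ is a {\bf deformation map of type II} if its graph is a subalgebra.

Let $D$ be of type I. Its cohomology is that of the Chevalley-Eilenberg complex $(C^p,d)$ of $\Gr(D)$ with coefficients in $\cG/\Gr(D)$, where $C^p=\Hom(\wedge^p\g,\h)$. Our degree $p$ is the degree $p+1$ of \cite{JST}. The {\bf controlling algebra of $D$} is the differential graded (dg) Lie algebra $\bigoplus_{p\geq1}C^p$ obtained by twisting by $D$. After rescaling the $C^p$ by signs, its bracket $[f,g]$ is the sum of
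\begin{equation}\label{eq:cup}
[f,g]_\cup(x_1,\dots,x_{p+q})=\sum_{\sigma\in S(p,q)}(-1)^\sigma[f(x_{\sigma(1)},\dots,x_{\sigma(p)}),g(x_{\sigma(p+1)},\dots,x_{\sigma(p+q)})]
\end{equation}
and of terms $\pm f(\eta(x,g(\cdots)),\cdots)$ and $\pm g(\eta(x,f(\cdots)),\cdots)$. Here $S(p,q)$ is the set of shuffles, and $\eta(x,u)$ is the $\g$-component of $[x,u]$. The map $D+D'$ is a deformation map if and only if $dD'+\frac12[D',D']=0$. The inner automorphisms given by $C^0=\h$ act on graphs, and we obtain a deformation problem with $d^1=d$ and $d^0=\pm d$.
\end{ex}

\begin{ex}
The Jacobi identity defines the scheme $\cL_n\subset\Hom(\wedge^2\K^n,\K^n)$, and $C^0=\gl_n$ acts by changes of basis. At a Lie algebra $\g$ we have $\ker d^1/\im d^0=H^2(\g,\g)$. The Lie algebra $\g$ is {\bf rigid} if its $\GL_n$-orbit is open.
\end{ex}

\begin{ex}\label{ex:com}
Let $A=\K\oplus\fm$ be a commutative local algebra of dimension $n$. The commutative associative products on the space $A$ with unit $1$ form a subscheme $\cC_n$ of $C^1=\Hom(\Sym^2\fm,A)$. Here $F$ is the associator, with values in $C^2=\Hom(\fm^{\otimes3},A)$, and $C^0=\Hom(\fm,A)$ acts by the changes of basis which fix $1$. Up to sign,
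$$d^0f(u,v)=uf(v)+vf(u)-f(uv),\qquad d^1\nu(u,v,z)=T(u,v,z)-T(z,u,v),$$
where $T(u,v,z)=u\,\nu(v,z)+\nu(u,vz)$.
\end{ex}

\begin{defi}
A pointed morphism $\iota:\cN\to\cM$ is a {\bf complete family} if the following holds for every small extension. Whenever $m'\in\widehat\cM(\Lambda')$ reduces to $\iota(n)$ with $n\in\widehat\cN(\Lambda)$, there are $\xi\in C^0$ and a lift $n'\in\widehat\cN(\Lambda')$ of $n$ such that $m'=\iota(n')+\eps\,d^0\xi$.
\end{defi}

\begin{lem}\label{lem:complete}
If $\iota$ is a complete family, then $\cN$ and $\cM$ are smoothly equivalent at their base points. If moreover the tangent space of $\cN$ maps injectively to $C^1/\im d^0$, then $\widehat\cO_\cN$ is the Kuranishi ring, and
$$\widehat\cO_{\cM,o}\cong\widehat\cO_\cN[[t_1,\dots,t_b]],\qquad b=\dim\im d^0.$$
\end{lem}

\begin{proof}
Choose a complement $\fc$ of $\ker d^0$ in $C^0$, and define
$$\Psi:(\fc\otimes\fm_\Lambda)\times\widehat\cN(\Lambda)\to\widehat\cM(\Lambda),\qquad\Psi(\zeta,n)=e^\zeta\cdot\iota(n).$$
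Suppose that $m'$ lifts $\Psi(\zeta,n)$, and choose a lift $\zeta'$ of $\zeta$. By completeness, $e^{-\zeta'}\cdot m'=\iota(n')+\eps\,d^0\xi$ with $\xi\in\fc$. Hence $m'=\Psi(\zeta'+\eps\xi,n')$. So $\Psi$ is smooth, which gives the first assertion. It also follows that $\widehat\cN$ maps smoothly to the functor of orbits. Under the extra hypothesis, both smooth morphisms are bijective on tangent spaces. This gives the remaining assertions.
\end{proof}

\begin{lem}\label{lem:linear}
Let $E^1\subset C^1$ and $E^2\subset C^2$ be subspaces with $F(o+E^1)\subset E^2$. Suppose that every $\nu\in C^1$ with $d^1\nu\in E^2$ lies in $E^1+\im d^0$. Then $\cN=\cM\cap(o+E^1)$ is a complete family.
\end{lem}

\begin{proof}
Write $m'=n''+\eps\nu$, where $n''\in o+E^1\otimes\fm_{\Lambda'}$ lifts $n$. Then $0=F(m')=F(n'')+\eps\,d^1\nu$, so $d^1\nu\in E^2$. Write $\nu=e+d^0\xi$ with $e\in E^1$. The point $n'=e^{-\eps\xi}\cdot m'=n''+\eps e$ lies on $\cM$ and on $o+E^1$.
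\end{proof}

\section{The controlling algebras and singularities of deformation maps of type I}\label{sec:I}

In this section, $L=L^1\oplus\cdots\oplus L^N$ is a finite-dimensional dg Lie algebra, and $\MC(L)\subset L^1$ is the scheme $dx+\frac12[x,x]=0$ with base point $0$.

\subsection{Realizations of a dg Lie algebra}

In this subsection, we reduce statements about singularities to statements about controlling algebras.

\begin{defi}
A deformation map $D$ of type I {\bf realizes} $L$ if $L$ embeds as a dg Lie subalgebra of the controlling algebra of $D$ in such a way that $H^p(L)\to H^p(C,d)$ is injective for all $p$ and bijective for $p=1$.
\end{defi}

\begin{pro}\label{pro:real}
If $D$ realizes $L$, then $\MC(L)$ is a complete family and $\widehat\cO_{\MC(L),0}$ is the Kuranishi ring of $D$. Every pointed affine $\K$-scheme is isomorphic to some $\MC(L)$.
\end{pro}

\begin{proof}
Suppose that $d\nu\in L^2$. Injectivity on $H^2$ gives $e\in L^1$ with $d(\nu-e)=0$. Surjectivity on $H^1$ then gives $\nu\in L^1+\im d^0$. Injectivity on $H^1$ says that $L^1\cap\im d^0=0$. Now apply Lemmas \ref{lem:linear} and \ref{lem:complete}.

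Given a pointed affine scheme, move the point to the origin and introduce new variables for products of variables until all equations have degree at most two. The equations now read $dx+\frac12[x,x]=0$ for a linear map $d:L^1\to L^2$ and a symmetric bilinear map $L^1\times L^1\to L^2$. Any two such maps make $L^1\oplus L^2$ a dg Lie algebra.
\end{proof}

\subsection{Homomorphisms}

In this subsection, we construct a homomorphism from $L$ by means of a Grassmann envelope. Homomorphisms $\fa\to\fb$ are the deformation maps of type I of the direct product $\fa\oplus\fb$. In this case $\eta=0$, so the bracket is \eqref{eq:cup}.

\begin{thm}\label{thm:hom}
Every $L$ is realized by a homomorphism $\phi:\fa\to\fb$ between perfect Lie algebras.
\end{thm}

\begin{proof}
Let $\widetilde L=L\oplus\K\delta$ be the graded Lie algebra in which $\delta$ has degree one, $[\delta,x]=dx$ for $x\in L$, and $[\delta,\delta]=0$. Let $U$ and $U'$ be vector spaces of dimension $m=N+3$. Put
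$$\fn=\bigoplus_{p=1}^N\wedge^p(U\oplus U')\otimes\widetilde L^p,\qquad[\alpha\otimes x,\beta\otimes y]=(\alpha\wedge\beta)\otimes[x,y].$$
The Koszul signs of the two factors cancel, so $\fn$ is an ordinary Lie algebra. Define
$$\fs=\fsl(U)\oplus\fsl(U'),\qquad\fa=\fs\ltimes U,\qquad\fb=\fsl(U\oplus U')\ltimes\fn,$$
where $U$ is abelian. The modules $U$ and $\fn$ have no trivial summands, so $\fa$ and $\fb$ are perfect. Let $\phi$ be the inclusion on $\fs$, and put $\phi(u)=u\otimes\delta$ for $u\in U$. This is a homomorphism.

For $x\in\widetilde L^p$, let $f_x\in\Hom(\wedge^p\fa,\fb)$ vanish when an argument lies in $\fs$, and put
$$f_x(u_1,\dots,u_p)=p!\,(u_1\wedge\cdots\wedge u_p)\otimes x,\qquad u_i\in U.$$
There are $\binom{p+q}{p}$ shuffles in \eqref{eq:cup}, so $[f_x,f_y]=f_{[x,y]}$. The cochains $f_x$ lie in the relative subcomplex $C^p_{\fs}=\Hom_\fs(\wedge^pU,\fb)$. On this subcomplex $d=[f_\delta,\cdot\,]$, because $U$ is abelian. Hence $x\mapsto f_x$ embeds $L$ as a dg Lie subalgebra.

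Put $h=\id_U-\id_{U'}\in\fb$. Since $N<m$, the space of $\fsl(U')$-invariants in $\fb$ is
$$\fsl(U)\oplus\K h\oplus\bigoplus_{p=1}^N\wedge^pU\otimes\widetilde L^p.$$
The $\fsl(U)$-modules $\wedge^pU$ with $0<p<m$ are irreducible and pairwise nonisomorphic, and none of them is trivial or adjoint. By Schur's lemma, $C_\fs$ is the sum of $\K h$ in degree zero, of $\widetilde L$, and of a line in degree $m$. Moreover $dh=-f_\delta$. Thus $H(C_\fs)$ is the sum of $H(L)$ and a line in degree $m$.

The factorization theorem of Hochschild and Serre \cite{HS} gives $H(\fa,\fb)\cong H(\fs,\K)\otimes H(C_\fs)$, where the inclusion of $C_\fs$ induces $c\mapsto1\otimes c$. Since $H^1(\fs,\K)=0$, the map $\phi$ realizes $L$.
\end{proof}

\subsection{Modified $r$-matrices}

In this subsection, we pass from homomorphisms to solutions $D:\g\to\g$ of
\begin{equation}\label{eq:MYBE}
[Dx,Dy]-D([Dx,y]+[x,Dy])=-\lambda[x,y].
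\end{equation}
By \cite{JST}, these are deformation maps of type I with $\h=\g$ and $\eta=[\cdot,\cdot]$. Their cohomology is that of the Lie algebra $\g_D=(\g,[\cdot,\cdot]_D)$ with coefficients in $(\g,\rho^D)$, where
$$[x,y]_D=[Dx,y]+[x,Dy],\qquad\rho^D(x)y=[Dx,y]-D[x,y].$$

\begin{thm}\label{thm:mod}
For every $\lambda\neq0$, every $L$ is realized by a modified $r$-matrix.
\end{thm}

\begin{proof}
Rescaling $D$ reduces us to $\lambda=1$. Take $\phi$ from Theorem \ref{thm:hom}. Let $\g=\fa\oplus\fb$ be the direct product, and put $D(a,b)=(a,b+2\phi a)$. For $x=(a,b)$ and $y=(a',b')$ we have
\begin{align*}
[x,y]_D&=2\big([a,a'],\,[b,b']+[\phi a,b']+[b,\phi a']\big),\\
\rho^D(x)y&=\big(0,\,[2\phi a,\,b'-\phi a']\big).
\end{align*}
The first formula gives \eqref{eq:MYBE}. It also shows that $(a,b)\mapsto2(a,b+\phi a)$ is an isomorphism $\g_D\to\fa\oplus\fb$. Let $\pi:\g_D\to\fa$ be its first component. By the second formula, the coefficient module is the direct sum of the trivial module $M=\{(a',\phi a')\}$ and of $\fb$, on which $\g_D$ acts through $\phi\pi$. The K\"unneth formula gives
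$$H(\g_D,\g)\cong\big(H(\fa,\fb)\otimes H(\fb,\K)\big)\oplus\big(H(\fa\oplus\fb,\K)\otimes M\big).$$
Therefore pullback along $\pi$ maps $H(\fa,\fb)$ injectively to $H(\g_D,\g)$. It is bijective in degree one, because $\fa$ and $\fb$ are perfect.

The pulled back cochains take values in the ideal $\fb$ and vanish when an argument lies in $\fb$. For such cochains the terms of the bracket which involve $\eta$ vanish. So pullback is an embedding of dg Lie algebras, and $D$ realizes $L$.
\end{proof}

\begin{cor}\label{cor:I}
Let $(X,x)$ be a pointed $\K$-scheme and let $\lambda\ne0$. Then $\widehat\cO_{X,x}$ is the Kuranishi ring of a homomorphism, of a crossed homomorphism of weight $\lambda$, and of a solution of \eqref{eq:MYBE}. Each of these three kinds of operators satisfies Murphy's law over $\K$.
\end{cor}

\begin{proof}
Combine Proposition \ref{pro:real} with Theorems \ref{thm:hom} and \ref{thm:mod}. For the trivial action, a crossed homomorphism of weight $\lambda$ into $(\fb,\lambda^{-1}[\cdot,\cdot])$ is a homomorphism into $\fb$.
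\end{proof}

\begin{ex}
Take $X=\Spec\K[t]/(t^{r+1})$ with $r\geq2$. We obtain a modified $r$-matrix with an infinitesimal deformation which extends to order $r$ but not to order $r+1$. Its controlling algebra is not formal, since formality forces a quadratic singularity \cite{GM}.
\end{ex}

\section{The singularities of deformation maps of type II}\label{sec:II}

In this section, we treat the remaining operators of \cite{JST}. A {\bf Rota-Baxter operator of weight $\lambda$} on $\g$ is a linear map $B:\g\to\g$ such that
\begin{equation}\label{eq:RB}
[Bx,By]=B([Bx,y]+[x,By]+\lambda[x,y]).
\end{equation}
It is a relative Rota-Baxter operator for the adjoint action. So Murphy's law for \eqref{eq:RB} implies Murphy's law for relative Rota-Baxter operators of the same weight.

\subsection{Operators of nonzero weight and matched pairs}

These cases follow from Section \ref{sec:I}.

\begin{cor}\label{cor:II}
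Rota-Baxter operators of a fixed weight $\lambda\neq0$ satisfy Murphy's law over $\K$. So do deformation maps of matched pairs of Lie algebras.
\end{cor}

\begin{proof}
The substitution $D=2B+\lambda\,\id$ turns \eqref{eq:RB} into \eqref{eq:MYBE} with $\lambda^2$ in place of $\lambda$. The deformation maps of a matched pair with trivial actions are the homomorphisms. Now apply Corollary \ref{cor:I}.
\end{proof}

\subsection{Operators of weight zero and Reynolds operators}

In this subsection, $\lambda=0$, and we need another construction. We say that an operator on $\g\otimes\Lambda$ has {\bf constant rank} if its image, and hence its kernel, is a direct summand. It follows directly from \eqref{eq:RB} that Rota-Baxter operators of constant rank correspond to triples $(\ff',\fk',c)$. Here the image $\ff'$ is a subalgebra, the kernel $\fk'$ is an $\ff'$-submodule, both are direct summands, and $c:\ff'\to(\g\otimes\Lambda)/\fk'$ is a bijective $1$-cocycle. The cocycle is given by $c(Bx)=x+\fk'$.

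\begin{lem}\label{lem:rank}
Let $B_0$ be a Rota-Baxter operator of weight zero with image $\ff$ and kernel $\fk$. If $\Hom_\ff(\fk,\g/\ff)=0$, then every deformation of $B_0$ over $\Lambda$ has constant rank.
\end{lem}

\begin{proof}
By induction, let $B$ be a deformation over $\Lambda'$ which has constant rank modulo $\eps$. Lift its kernel modulo $\eps$ to a free summand $\fk'$. On $\fk'$ we have $B=\eps\tau$ for a linear map $\tau:\fk\to\g$. For $k\in\fk'$ and $x\in\g$, equation \eqref{eq:RB} gives
$$\eps[B_0x,\tau k]=B[Bx,k]+\eps B_0[x,\tau k].$$
Since $[Bx,k]\in\fk'+\eps\g$, the right side lies in $\eps\tau[B_0x,k]+\eps\ff$. Thus $\tau$ induces a module map $\fk\to\g/\ff$, which must vanish. Write $\tau=B_0\tau'$. Then $B$ kills the free summand $\{k-\eps\tau'k\mid k\in\fk'\}$. On a complementary summand $B$ is split injective, since it is injective modulo $\fm_{\Lambda'}$.
\end{proof}

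For a scheme $Y$, let $TY$ be its tangent scheme, so that $TY(\Lambda)=Y(\Lambda[s]/(s^2))$.

\begin{lem}\label{lem:tangent}
For every affine $\K$-scheme $X$ there is a bilinear map $\beta:V_1\times V_2\to V_3$ such that an open subscheme of $T(\beta^{-1}(0))$ is the product of $X$ and a nonempty smooth variety.
\end{lem}

\begin{proof}
Let $X\subset\bA^r$ be given by the equations $f_i(y)=0$. Let $X'\subset\bA^{r+1}$ be given by $t^2=0$ and $tf_i(y)=0$. The further equations of $TX'$ are $2t\dot t=0$ and $\dot tf_i(y)+t\,df_i(\dot y)=0$. Hence the open subscheme $\dot t\neq0$ of $TX'$ is $X\times\bA^r\times\Gm$.

Embed $X'$ in some $\bA^e$ so that its equations have degree at most two. Homogenize and polarize them to obtain bilinear forms $Q_j$ on $V_1=V_2=\K^{e+1}$. Put $\beta(a,b)=(a\wedge b,(Q_j(a,b))_j)$. The open subscheme $a_0b_0\neq0$ of $\beta^{-1}(0)$ is $X'\times\Gm^2$. Finally, $T$ preserves products and open immersions.
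\end{proof}

\begin{thm}\label{thm:zero}
Rota-Baxter operators of weight zero satisfy Murphy's law over $\K$.
\end{thm}

\begin{proof}
Take $\beta$ from Lemma \ref{lem:tangent}. Let $\fp=V_1\oplus V_2\oplus V_3$ be the Lie algebra whose only nonzero brackets are $[v_1,v_2]=-[v_2,v_1]=\beta(v_1,v_2)$. It has an invertible derivation $\partial_0$, equal to $1$ on $V_1\oplus V_2$ and to $2$ on $V_3$. Consider the $\fp$-module
$$K=(\K u_1\oplus V_2)\oplus(\K u_2\oplus V_1),$$
in which $(v_1,v_2,v_3)$ sends $u_1$ to $v_2$, sends $u_2$ to $v_1$, and kills $V_1$ and $V_2$. Put $\ff=(\fp\ltimes K)\oplus\K h$, with $K$ abelian and $h$ central. Let $\ff$ act on $Q=K\oplus\K q_0$ as follows. The algebra $\fp$ acts on $K$ and kills $q_0$. An element $k\in K$ kills $K$ and sends $q_0$ to $k$. The element $h$ acts as the identity. Put $\g=\ff\ltimes Q$, with $Q$ abelian.

Let $\Ret$ be the scheme of homomorphisms $\psi:\ff\to\fp$ which are the identity on $\fp$. Such a map is given by a central element $\psi h$, an element $\psi u_1$ which commutes with $V_1$, and an element $\psi u_2$ which commutes with $V_2$. The only further condition is $[\psi u_1,\psi u_2]=0$. It reads $\beta(a,b)=0$, where $a$ is the $V_1$-component of $\psi u_1$ and $b$ is the $V_2$-component of $\psi u_2$. So $\Ret$ is the product of $\beta^{-1}(0)$ and an affine space. By Lemma \ref{lem:tangent}, it suffices to realize the singularity of $T\Ret$ at an arbitrary point $(\psi_0,\dot\psi_0)$.

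A point of $T\Ret$ consists of a retraction $\psi$ and a $1$-cocycle $\dot\psi:\ff\to\fp$ which vanishes on $\fp$, where $\ff$ acts through $\psi$. Put $\fk=\ker\psi_0$, so that $\g/\fk=\fp\oplus Q$. The cocycle
$$c_0:\ff\to\fp\oplus Q,\qquad c_0(x)=(\partial_0\psi_0x+\dot\psi_0x,\ x\cdot q_0)$$
maps $\fp$ bijectively to $\fp$ and induces a bijection $\ff/\fp\to Q$. Thus $(\ff,\fk,c_0)$ defines a Rota-Baxter operator $B_0$. The element $h$ acts by $0$ on $\fk$ and by $1$ on $\g/\ff$. By Lemma \ref{lem:rank}, the deformations of $B_0$ are the deformations $(\ff',\fk',c)$ of this triple. We describe them.

Every cocycle $z:\ff\to Q$ satisfies $z(x)=x\cdot z(h)$, so $Z^1(\ff,Q)\cong Q$. The subalgebra $\ff'$ is the graph of a cocycle with values in $Q\otimes\fm_\Lambda$. Hence $\ff'=e^{\ad q}(\ff\otimes\Lambda)$ for a unique $q\in Q\otimes\fm_\Lambda$. After splitting off this smooth factor, we have $\ff'=\ff\otimes\Lambda$.

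The submodule $\fk'$ is stable under $\ad h$, which is the projection onto $Q\otimes\Lambda$. Its image under this projection is zero by Nakayama's lemma. So $\fk'$ is an ideal of $\ff\otimes\Lambda$ complementary to $\fp\otimes\Lambda$. That is, $\fk'=\ker\psi$ for a unique $\psi\in\widehat{\Ret}(\Lambda)$.

The $Q$-component of $c$ varies in $Z^1(\ff,Q)\otimes\Lambda$. The $\fp$-component restricts to a derivation $\partial$ of $\fp\otimes\Lambda$, and is therefore uniquely of the form $\partial\psi+\dot\psi$ with $(\psi,\dot\psi)\in T\Ret(\Lambda)$. Conversely, all these data may be chosen freely, since bijectivity of $c$ is checked modulo $\fm_\Lambda$. Therefore the formal neighborhood of $B_0$ is that of a point of $Q\times Q\times\Der(\fp)\times T\Ret$ above $(\psi_0,\dot\psi_0)$.
\end{proof}

\begin{cor}\label{cor:Rey}
Murphy's law over $\K$ holds for $\cO$-operators, for twisted Rota-Baxter operators, for solutions of \eqref{eq:MYBE} with $\lambda=0$, and for Reynolds operators.
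\end{cor}

\begin{proof}
Each of the first three equations contains \eqref{eq:RB} with $\lambda=0$ as a special case. With the convention of \cite{JST}, a Reynolds operator $J$ satisfies $[Ju,Jv]=Jw$, where $w=[Ju,v]+[u,Jv]+[Ju,Jv]$. Suppose that $1+J$ is invertible, and put $B=(1+J)^{-1}J$. For $x=(1+J)u$ and $y=(1+J)v$, equation \eqref{eq:RB} with $\lambda=0$ becomes
$$(1+J)[Ju,Jv]=J(w+[Ju,Jv]),$$
which is the Reynolds identity. This identifies an open subscheme of the scheme of Reynolds operators with the scheme of Rota-Baxter operators for which $1-B$ is invertible. Any $B_0$ can be moved into the latter by rescaling, and rescaling is an automorphism of the scheme of operators of weight zero.
\end{proof}

\section{The singularities of the scheme of Lie algebras}\label{sec:Lie}

In this section, the Lie bracket itself is deformed. The equations of $X$ can no longer be stored in fixed structure constants, so we store them in a system of weights.

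\subsection{Configurations of points and lines}

In this subsection, we recall the construction of von Staudt in the form which we need; compare \cite{KM,Mn}.

An {\bf incidence structure} consists of finite sets $I\supset\{1,2,3,4\}$ and $J$ and a subset $\Sigma\subset I\times J$. Its {\bf configuration scheme} is the $\Q$-scheme of tuples of points $p_i$ and lines $\ell_j$ of $\mathbb P^2$ such that $\ell_j(p_i)=0$ for $(i,j)\in\Sigma$ and such that $p_1,\dots,p_4$ form the standard frame. In affine coordinates $(u,v)$, this frame consists of $(0,0)$, $(1,1)$ and the horizontal and vertical points at infinity. Further incidences and coincidences are allowed.

\begin{lem}\label{lem:Staudt}
Every closed subscheme $X\subset\bA^r_\Q$ is isomorphic to an open subscheme of a configuration scheme. We can arrange that $p_{4+s}=(x_s,0)$ for $1\leq s\leq r$, that all points and lines are given by polynomial vectors $p_i(x)$ and $\ell_j(x)$ without zeros, and that every automorphism of the incidence structure fixes the indices $1,\dots,r+4$.
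\end{lem}

\begin{proof}
Start with the frame, the horizontal axis, and $r$ points on that axis. The open subscheme where these $r$ points are finite is $\bA^r$. We may adjoin a line incident to two earlier points which are distinct everywhere on $\bA^r$. This does not change the scheme over $\bA^r$, and the new line is given by a cross product. Dually, we may adjoin the intersection of two lines which are everywhere distinct.

In this way we obtain the line at infinity, the diagonal, and the horizontal and vertical lines through any finite point already constructed. Using the diagonal, we can pass between the lines $u=a$ and $v=a$. Suppose that $(a,0)$, $(b,0)$ and $(c,0)$ have been constructed. Join $(0,0)$ to $(1,a)$, draw the parallel line through $(0,c)$, and intersect it with $u=b$. This gives $(b,ab+c)$, and then $(ab+c,0)$. Hence we can construct $(f(x),0)$ for every polynomial $f$ with nonnegative integer coefficients. Write each equation of $X$ as $f=g$ with two such polynomials, and require $(f,0)$ to lie on the line $u=g$. These incidences cut out $X$.

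Finally, let $i\leq r+4$. Construct a new copy of a frame point which is everywhere distinct from $p_i$, and join it to $p_i$. This adds one line at the index $i$, creates a point on three lines, and adds no line at any other point. By repeating this, we make the numbers of lines at $1,\dots,r+4$ distinct and larger than at all other indices.
\end{proof}

\subsection{The Lie algebra of a configuration}

In this subsection, we keep the incidence structure of Lemma \ref{lem:Staudt}. Let $\ft^*$ be the vector space with basis $\sigma$, $\alpha_i$ $(i\in I)$ and $\varphi_j$ $(j\in J)$. Let $\fn$ be the direct sum of the following weight spaces, where $V=\K^3$ and where $y_{ij}$ is present only for $(i,j)\notin\Sigma$:
$$\begin{array}{c|cccccc}
\text{space}&\K a_i&\K b_i&\K f_j&V&\K y_{ij}&\K z_j\\ \hline
\text{weight}&\alpha_i&\sigma-\alpha_i&\varphi_j&\sigma&\varphi_j+\alpha_i&\varphi_j+\sigma\\
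\text{height}&1&1&1&2&2&3
\end{array}$$
The height is a linear function of the weight. Inspecting sums of two weights, we see that a skew-symmetric bracket on $\fn\otimes\Lambda$ which respects the weights has the form
\begin{equation}\label{eq:br}
[a_i,b_i]=p_i,\qquad[f_j,v]=\ell_j(v)z_j,\qquad[f_j,a_i]=s_{ij}y_{ij},\qquad[y_{ij},b_i]=c_{ij}z_j,
\end{equation}
with $p_i\in V\otimes\Lambda$, $\ell_j\in V^*\otimes\Lambda$ and $s_{ij},c_{ij}\in\Lambda$. The only triples whose weights add up to a weight are the $(f_j,a_i,b_i)$. So the Jacobi identity says exactly that
\begin{equation}\label{eq:Jac}
\ell_j(p_i)=0\quad\text{for }(i,j)\in\Sigma,\qquad\ell_j(p_i)=s_{ij}c_{ij}\quad\text{for }(i,j)\notin\Sigma.
\end{equation}
For a point $x$ of $X$ with values in $\K$ or in $\Lambda$, put $p_i=p_i(x)$, $\ell_j=\ell_j(x)$, $s_{ij}=1$ and $c_{ij}=\ell_j(p_i)$. This defines a nilpotent Lie algebra $\fn_x$. Let $\g_x=\ft\ltimes\fn_x$, where $\ft$ acts by the weights, and let $n=\dim\ft+\dim\fn$.

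\begin{lem}\label{lem:der}
For $x\in X(\Lambda)$, the derivations of $\fn_x$ which preserve the weight spaces are the elements of $\ft\otimes\Lambda$.
\end{lem}

\begin{proof}
Such a derivation preserves the lines spanned by $p_1,\dots,p_4$, so it is scalar on $V$. Subtracting an element of $\ft\otimes\Lambda$, we may assume that it kills $V$, the $a_i$ and the $f_j$. By the first three formulas of \eqref{eq:br}, it then kills the $b_i$, the $z_j$ and the $y_{ij}$.
\end{proof}

\begin{thm}\label{thm:Lie}
Let $X$ be an affine $\Q$-scheme. The solvable Lie algebras $\g_x$, $x\in X(\K)$, have the following properties.
\begin{itemize}
\item[\rm(i)] The center of $\g_x$ is zero and all its derivations are inner.
\item[\rm(ii)] The Kuranishi ring of $\g_x$ is $\widehat\cO_{X_\K,x}$, and $\widehat\cO_{\cL_n,\g_x}\cong\widehat\cO_{X_\K,x}[[t_1,\dots,t_{n^2-n}]]$.
\item[\rm(iii)] The morphism $\GL_n\times X_\K\to\cL_n$ is smooth. In particular, its image is open.
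\item[\rm(iv)] If $\g_x\cong\g_{x'}$, then $x=x'$.
\end{itemize}
Consequently, the schemes $\cL_n$ satisfy Murphy's law over $\Q$.
\end{thm}

\begin{proof}
(i) The weights of $\fn$ are nonzero and span $\ft^*$, so the center is zero. A derivation $\partial$ of nonzero weight is inner, because $[\ad h,\partial]=-\ad(\partial h)$ for $h\in\ft$. For a derivation of weight zero, the same formula gives $\partial\ft=0$, and Lemma \ref{lem:der} applies.

(ii) and (iii). We show that $X_\K\to\cL_n$ is a complete family at $x$. Let $\mu$ be a Lie bracket over $\Lambda'$ which reduces modulo $\eps$ to $\g_\xi$, where $\xi\in\widehat X(\Lambda)$. All changes of basis below are congruent to the identity modulo $\eps$.

Let $\Phi$ be the set of weights, including zero. Choose $h\in\ft$ such that evaluation at $h$ is injective on $\Phi+\Phi$. The generalized eigenspaces of the derivation $\mu(h,\cdot)$, regarded as a $\K$-linear operator, are direct summands over $\Lambda'$. They are therefore free, and they reduce to the weight spaces modulo $\eps$. Eigenvalues add under $\mu$. So after a change of basis $\mu$ respects the weights, and its restriction to $\fn\otimes\Lambda'$ satisfies \eqref{eq:br} and \eqref{eq:Jac}.

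Change the basis of $V$ so that $p_1,\dots,p_4$ give the standard frame. By \eqref{eq:Jac}, the $p_i$ and $\ell_j$ define a $\Lambda'$-point $\xi'$ of the configuration scheme. It lifts $\xi$, so it lies in the open subscheme $X$. Rescale $b_i$, $z_j$ and $y_{ij}$ so that $p_i=p_i(\xi')$, $\ell_j=\ell_j(\xi')$ and $s_{ij}=1$. By \eqref{eq:Jac}, the bracket on $\fn\otimes\Lambda'$ is now that of $\fn_{\xi'}$.

By Lemma \ref{lem:der}, the action of the zero weight space on $\fn_{\xi'}$ is a homomorphism from this space to the abelian Lie algebra $\ft\otimes\Lambda'$. It is the identity modulo $\eps$. Using it as a last change of basis, we obtain $\g_{\xi'}$. So the family is complete. As in the proof of Lemma \ref{lem:complete}, the morphism in (iii) is smooth at $(1,x)$. By equivariance it is smooth everywhere.

Now let $\xi\in\widehat X(\K[\eps]/(\eps^2))$ be such that $\g_\xi$ is a trivial deformation. Its cocycle has weight zero, so it is the coboundary of a map of weight zero. Hence an automorphism of $V\otimes\K[\eps]/(\eps^2)$ carries each $p_i(x)$ to a multiple of $p_i(\xi)$. It fixes the frame, so it is scalar, and $\xi=x$. Lemma \ref{lem:complete} now gives (ii), since $\dim\im d^0=n^2-n$ by (i).

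(iv) The subalgebra $\ft$ is a Cartan subalgebra, and Cartan subalgebras are conjugate. So there is an isomorphism $\g_x\to\g_{x'}$ which preserves $\ft$. It permutes the weights linearly. It fixes $\sigma$, the only nonzero weight of multiplicity three. The pairs of nonzero weights with sum $\sigma$ are the $\{\alpha_i,\sigma-\alpha_i\}$. The nonzero weights $\gamma$ for which $\gamma+\sigma$ is a weight are the $\varphi_j$. Moreover, $(i,j)\notin\Sigma$ if and only if the sum of $\varphi_j$ and some member of the $i$-th pair is a weight. Thus the isomorphism induces an automorphism of the incidence structure, which fixes $1,\dots,r+4$. For these $i$, its restriction to $V$ carries $p_i(x)$ to a multiple of $p_i(x')$. As before, this restriction is scalar, and $x=x'$.
\end{proof}

\begin{cor}\label{cor:list}
A complete local $\K$-algebra is the Kuranishi ring of a Lie algebra if and only if it is isomorphic to $\widehat\cO_{X_\K,x}$ for some $\Q$-scheme $X$ and some $x\in X(\K)$.
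\end{cor}

\begin{proof}
Only the necessity remains to be shown. Let $\g$ have an orbit of dimension $b$. Choose $b$ structure constants whose differentials are independent at some point of the orbit. They define a map $c$ to $\bA^b$ which is \'etale on a nonempty open subset of the orbit. Since $\Q^b$ is dense, this subset contains a point $o$ with $c(o)\in\Q^b$. At $o$ we have $C^1=\ker c\oplus\im d^0$. Apply Lemmas \ref{lem:linear} and \ref{lem:complete} with $E^1=\ker c$ and $E^2=C^2$. The resulting scheme $\cL_n\cap\{c=c(o)\}$ is defined over $\Q$.
\end{proof}

\begin{cor}\label{cor:rigid}
Let $k\subset\K$ be a number field.
\begin{itemize}
\item[\rm(i)] For every finite-dimensional commutative local $k$-algebra $A_0$ with residue field $k$, the algebra $A_0\otimes_k\K$ is the Kuranishi ring of a rigid solvable Lie algebra.
\item[\rm(ii)] There is a solvable Lie algebra $\g$ with $H^2(\g,\g)=0$ which can be defined over a subfield $k'\subset\K$ if and only if $k'\supset k$.
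\end{itemize}
\end{cor}

\begin{proof}
For (i), regard $X=\Spec A_0$ as a $\Q$-scheme, and let $x$ be given by $A_0\to k\subset\K$. The scheme $X_\K$ is finite, so the orbit of $\g_x$ is open by Theorem \ref{thm:Lie}(iii). For (ii), take $A_0=k$. Then $\g_x$ is defined over $k$. If it can be defined over $k'$, then $\g_{\tau x}\cong\g_x$ for every automorphism $\tau$ of $\K$ over $k'$. By Theorem \ref{thm:Lie}(iv), every such $\tau$ fixes $k$ pointwise. Hence $k\subset k'$.
\end{proof}

\section{The singularities of commuting matrices and Hilbert schemes of points}\label{sec:Hilb}

In this section, we consider the deformation maps of the direct product $\K^d\oplus\gl_n$, where $\K^d$ is abelian. Neither the structure constants nor a torus are now at our disposal. We first realize a singularity by a graded commutative algebra concentrated in degrees at most three. We then enlarge this algebra so that no other deformations survive, apart from free parameters.

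\subsection{Graded algebras in degrees at most three}

In this subsection, we use two published results. Let $X$ be a $\Q$-scheme and let $x\in X(\K)$.

By Vakil \cite[Theorem 1.1 (M2a) and Section 4]{Va}, there is a smooth connected projective surface $Z$, with very ample canonical bundle $\omega$ and with $H^1(Z,\cO_Z)=0$, whose versal deformation space is smoothly equivalent to $(X_\K,x)$.

By Ein and Lazarsfeld \cite{EL}, if $H$ is very ample on a surface, then $\omega\otimes H^{e}$ has property $N_p$ for $e\geq p+3$. We take $H=\omega$, $p=2$ and $e=5$. Property $N_2$ means that
$$R=\bigoplus_{j\geq0}H^0(Z,\omega^{6j})$$
is the quotient of $S=\Sym R_1$ by an ideal generated by a space $I_2$ of quadrics, and that the syzygies among these quadrics are generated by linear ones. By Kodaira vanishing, $H^1(Z,\omega^{6j})=0$ for $j\geq1$.

Let $\cN_0$ be the scheme of pairs of linear maps $\beta:\Sym^2R_1\to R_2$ and $\gamma:R_1\otimes R_2\to R_3$ such that $\gamma(p,\beta(p',p''))$ is symmetric in $p,p',p''$. Its base point is the product of $R$.

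\begin{pro}\label{pro:N0}
The pointed scheme $\cN_0$ is smoothly equivalent to $(X_\K,x)$.
\end{pro}

\begin{proof}
Let $(\beta,\gamma)\in\widehat\cN_0(\Lambda)$. Then $\ker\beta$ is a free summand which lifts $I_2$. The induced map
$$(S_3\otimes\Lambda)/S_1\ker\beta\longrightarrow R_3\otimes\Lambda$$
is bijective modulo $\fm_\Lambda$ and has a free target, so it is bijective. Thus $S_1\otimes\ker\beta\to S_3\otimes\Lambda$ has a free cokernel, and all linear syzygies lift. Since these generate the syzygies, $(S\otimes\Lambda)/(\ker\beta)$ is flat over $\Lambda$. Conversely, the ideal of a flat graded quotient of $S\otimes\Lambda$ which lifts $R$ is generated by quadrics, by Nakayama's lemma. Such a quotient gives a point of $\widehat\cN_0$ once bases are chosen in degrees two and three. Hence $\widehat\cN_0$ is smooth over the functor of these quotients.

This functor is the formal neighborhood of $Z$ in the Hilbert scheme of $\operatorname{Proj}S$. Indeed, for an embedded deformation $Z_\Lambda$, the vanishing of $H^1(Z,\cO_Z(j))$ for $j\geq0$ shows that $\bigoplus_jH^0(\cO_{Z_\Lambda}(j))$ is flat and lifts $R$. It is a quotient of $S\otimes\Lambda$ by Nakayama's lemma, and this construction is inverse to $\operatorname{Proj}$.

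Finally, $H^1(Z,\cO_Z)=0$ implies that $\cO_{Z_\Lambda}(1)\cong\omega^6_{Z_\Lambda/\Lambda}$. This bundle and its sections extend to every lift of $Z_\Lambda$ over $\Lambda'$. So embedded deformations of $Z$ are smooth over abstract ones.
\end{proof}

\begin{lem}\label{lem:R}
{\rm(i)} A linear map $\chi:R_1\to R_2$ with $p\chi(p')=p'\chi(p)$ for all $p,p'\in R_1$ is multiplication by a unique element of $R_1$.

{\rm(ii)} A linear map $g:R_3\to R_2$ with $p'g(ps)=p\,g(p's)$ for all $p,p'\in R_1$ and $s\in R_2$ is zero.
\end{lem}

\begin{proof}
The ring $R$ is a domain. In (i), the quotient $\chi(p)/p$ does not depend on $p\neq0$. It is a rational section of $\omega^6$, and it is regular because $R_1$ has no base points. In (ii), the quotient $g(pp'p'')/pp'p''$ does not change when one nonzero factor is replaced by another. In the same way, it is a regular section of $\omega^{-6}$, and so it is zero. The products $pp'p''$ span $R_3$.
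\end{proof}

\subsection{The local algebra of a colored graph}

In this subsection, we glue $R/R_{\geq4}$ to an algebra defined by a graph.

Let $q>\dim R_1+\dim R_3+5$ be a power of two. The graph $\Gamma$ has the vertices $(\xi,\eta)_+$ and $(\xi',\eta')_-$, with coordinates in $\mathbb F_q$. These two vertices are joined when $\eta+\eta'=\xi\xi'$. Thus $\Gamma$ is the incidence graph of the points and the nonvertical lines of $\mathbb F_q^2$, and its two sides play symmetric roles.

Put $t(\xi,\xi')=\xi+\xi'$ for $\xi\neq\xi'$, and $t(\xi,\xi)=1$. Adding $t(\xi,\xi')$ to both $\eta$ and $\eta'$ is an involution on the set of edges. Its orbits are called {\bf colors}. Choose a set $P$ of $\dim R_1$ vertices of the form $(\xi,0)_+$ with $\xi\neq0$. Choose $\dim R_3$ colors with $\xi=0$ and call them {\bf special}. No edge of a special color meets $P$. A pair $(i,k)$ of vertices is {\bf null} if $i$ and $k$ are not adjacent and are not both in $P$. We allow $i=k$.

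\begin{lem}\label{lem:graph}
{\rm(i)} The graph $\Gamma$ is bipartite and $q$-regular. Two distinct vertices have at most one common neighbor, and at most two colors occur at both of them.

{\rm(ii)} Every color consists of two disjoint edges, at least one of which does not meet $P$.

{\rm(iii)} For every vertex $k$, the vertices $i\neq k$ for which $(i,k)$ is null span a connected subgraph $\Gamma_k$.
\end{lem}

\begin{proof}
A color determines $(\xi,\xi')$, and a vertex lies on at most one edge with given $(\xi,\xi')$. So two vertices on opposite sides share at most one color. Two distinct vertices $(\xi,\eta_1)_+$ and $(\xi,\eta_2)_+$ share a color only when $t(\xi,\xi')=\eta_1+\eta_2$, which holds for at most two values of $\xi'$. Positive vertices with different $\xi$ share no color. The negative side is symmetric, and the other assertions of (i) are clear. Part (ii) holds because $t$ does not vanish.

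For (iii), we may assume by symmetry that $k$ is a point of the plane. Then $\Gamma_k$ is obtained by removing the lines through $k$ and fewer than $q$ points, among them $k$. Every remaining line contains a remaining point. Let $u$ and $u'$ be remaining points. Since $q^2>5q$, there is a remaining point $v$ which is not on the vertical lines through $u$ and $u'$ and not on the lines $ku$ and $ku'$. The lines $uv$ and $u'v$ are vertices of $\Gamma_k$, and they connect $u$ to $u'$.
\end{proof}

Let $V$ have a basis $e_i$ indexed by the vertices. Identify $R_1$ with the span of the $e_i$ with $i\in P$, and let $Y$ be the span of the other $e_i$. Let $W$ have the colors as a basis, and identify $R_3$ with the span of the special colors. Define a commutative algebra
$$A=\K\oplus\fm,\qquad\fm=V\oplus R_2\oplus W,$$
as follows. For adjacent vertices, $e_ie_j$ is the color of the edge $ij$. The products $R_1\times R_1\to R_2$ and $R_1\times R_2\to R_3$ are those of $R$. All other products of basis vectors of $\fm$ are zero. A triple product of basis vectors of $\fm$ vanishes unless all three lie in $R_1$, so $A$ is associative. We have
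\begin{equation}\label{eq:A}
\fm^2=VV=R_2\oplus W,\qquad\fm^3=R_3,\qquad\fm W=0,\qquad YV\subset W,\qquad Y\fm^2=0.
\end{equation}

\begin{lem}\label{lem:detect}
{\rm(i)} If a color $w$ occurs at the vertex $j$, then its coefficient in every element of $e_j\fm^2$ is zero.

{\rm(ii)} Let $r\in A$. If $e_jr\in R_3$ for all $j\notin P$, with at most four exceptions, then $r\in\fm^2$.
\end{lem}

\begin{proof}
If $j\notin P$, then $e_j\fm^2=0$. If $j\in P$, then $w$ is not special, while $e_j\fm^2\subset R_3$. This proves (i). In (ii), the constant term of $r$ is clearly zero. By the choice of $q$, every vertex $l$ has a neighbor $j\notin P$ which is not an exception and for which the color $e_je_l$ is not special. The coefficient of this color in $e_jr$ is the coefficient of $e_l$ in $r$, which is therefore zero.
\end{proof}

\subsection{Deformations of the local algebra}

In this subsection, we apply Lemma \ref{lem:linear} to Example \ref{ex:com}. Let $E^1$ be the space of all $\nu\in\Hom(\Sym^2\fm,A)$ such that
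\begin{gather*}
\nu(R_1,R_1)\subset R_2\oplus W,\qquad\nu(Y,V)\subset W,\qquad\nu(R_1,R_2)\subset R_3,\\
\nu(Y,R_2)=\nu(V,W)=\nu(\fm^2,\fm^2)=0.
\end{gather*}
Let $E^2$ be the space of trilinear maps $\fm^{\otimes3}\to R_3$ which vanish when an argument lies in $Y\oplus\fm^2$. The product of $A$ lies in $E^1$. The associator of any product in $E^1$ lies in $E^2$, and it involves only the components $\Sym^2R_1\to R_2$ and $R_1\otimes R_2\to R_3$. Hence
\begin{equation}\label{eq:N}
\cC_n\cap E^1=\cN_0\times\Hom(\Sym^2V,W).
\end{equation}

\begin{pro}\label{pro:key}
If $d^1\nu\in E^2$, then $\nu\in E^1+\im d^0$.
\end{pro}

\begin{proof}
The hypothesis says that $T(u,v,z)=u\,\nu(v,z)+\nu(u,vz)$ is totally symmetric when some argument lies in $Y\oplus\fm^2$, and is symmetric modulo $R_3$ on $R_1\times R_1\times R_1$. This remains true when we change $\nu$ by a coboundary $d^0f$. A map $f$ given on one summand of $\fm$ is extended by zero on the others. We write $\nu_{ik}=\nu(e_i,e_k)$.

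\smallskip
{\em Step 1. For a null pair, $\nu_{ik}\in\K e_i+\K e_k+\fm^2$.} If $(j,k)$ is also null, then the symmetry of $T$ gives
\begin{equation}\label{eq:null}
e_j\nu_{ik}=e_i\nu_{jk}.
\end{equation}
Taking $j\neq i$ and comparing $V$-components, we see that $\nu_{ik}$ has no constant term. Let $l\neq i,k$. By Lemma \ref{lem:graph}(i), the vertex $l$ has a neighbor $j\notin P$ which is not adjacent to $k$, and for which the color $e_je_l$ is not special and does not occur at $i$. This color has coefficient zero on the right of \eqref{eq:null}. Its coefficient on the left is the coefficient of $e_l$ in $\nu_{ik}$.

\smallskip
{\em Step 2. We may assume that $\nu_{ik}\in\fm^2$ for all null pairs with $i\neq k$.} Write $\nu_{ik}\equiv\lambda_{ik}e_i+\lambda_{ki}e_k$ modulo $\fm^2$. For an edge $ij$ of $\Gamma_k$, compare the coefficients of its color in \eqref{eq:null}. By Lemma \ref{lem:detect}(i), we get $\lambda_{ik}=\lambda_{jk}$. Since $\Gamma_k$ is connected, $\lambda_{ik}=\lambda_k$ depends only on $k$. Subtract $d^0f$, where $f:V\to\K$ is given by $f(e_k)=\lambda_k$.

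\smallskip
{\em Step 3. If $ab$ and $a'b'$ are the two edges of a color $w$, then $r=\nu_{ab}-\nu_{a'b'}$ lies in $\fm^2$. Moreover, $\nu_{aa}\in\fm^2$ for $a\notin P$.} A vertex $j\notin P\cup\{a,b\}$ is not adjacent to both $a$ and $b$. If it is not adjacent to $b$, say, then $T(e_j,e_a,e_b)=e_a\nu_{jb}$. By Step 2,
\begin{equation}\label{eq:T}
T(e_j,e_a,e_b)\in e_a\fm^2+e_b\fm^2\subset R_3.
\end{equation}
The same holds for the edge $a'b'$. For every $j$ we have
$$e_jr=T(e_j,e_a,e_b)-T(e_j,e_{a'},e_{b'}).$$
So $r\in\fm^2$ by Lemma \ref{lem:detect}(ii). Now suppose that $a\notin P$, and take $j=a$. Since $e_ar=0$, we obtain
$$e_b\nu_{aa}=T(e_a,e_a,e_b)=T(e_a,e_{a'},e_{b'})\in e_{a'}\fm^2+e_{b'}\fm^2,$$
where we used \eqref{eq:T} for the edge $a'b'$. Compare the coefficients of $w$ by Lemma \ref{lem:detect}(i). We find that $e_a$ has coefficient zero in $\nu_{aa}$, so $\nu_{aa}\in\fm^2$ by Step 1.

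\smallskip
{\em Step 4. We may assume that $\nu(Y,V)\subset\fm^2$ and $\nu(V,W)=0$.} For each color $w$, choose an edge $ab$ of this color which does not meet $P$. Add $d^0f$, where $f:W\to A$ is given by $f(w)=\nu_{ab}$. This does not change $\nu$ on null pairs. Now $\nu$ vanishes on the chosen edges, and it takes values in $\fm^2$ on the other edges by Step 3. This gives the first assertion. Any vertex $j$ forms a null pair with one end of the chosen edge, say with $b$. Hence
$$\nu(e_j,w)=T(e_j,e_a,e_b)=e_a\nu_{jb}\in Y\fm^2=0.$$

\smallskip
{\em Step 5. We may further assume that $\nu(V,V)\subset\fm^2$, $\nu(Y,V)\subset W$ and $\nu(Y,R_2)=0$.} For $y\in Y$ and $p,p'\in R_1$, the symmetry of $T$ and Step 4 give
\begin{equation}\label{eq:ypp}
y\,\nu(p,p')+\nu(y,pp')=p\,\nu(y,p')\in R_3.
\end{equation}
Thus $Y\nu(I_2)\subset R_3$, and $\nu(I_2)\subset\fm^2$ by Lemma \ref{lem:detect}(ii). So the $(\K\oplus V)$-component of $\nu$ on $\Sym^2R_1$ factors through a map $f:R_2\to\K\oplus V$. Adding $d^0f$ preserves Step 4 and gives $\nu(V,V)\subset\fm^2$. Equation \eqref{eq:ypp} now reads
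$$\nu(y,pp')=p\,\nu(y,p')=p'\nu(y,p).$$
By Lemma \ref{lem:R}(i), the $R_2$-component of $\nu(y,p)$ is $f'(y)p$ for a linear map $f':Y\to R_1$. Subtract $d^0f'$. This preserves Step 4 and the inclusion $\nu(V,V)\subset\fm^2$. Now $\nu(Y,R_1)\subset W$, and hence $\nu(Y,R_2)=0$. For $y,y'\in Y$ we get $p\,\nu(y,y')=y\,\nu(p,y')=0$. Since $R$ is a domain, $\nu(y,y')\in W$.

\smallskip
{\em Step 6. We may further assume that $\nu(R_1,R_2)\subset R_3$.} For $p,p',p''\in R_1$ we have $p\,\nu(p',p'')\in R_3$. So $\nu(p,p'p'')$ is symmetric modulo $R_3$. Since $R_3=S_3/S_1I_2$, there is a linear map $g:R_3\to A$ such that
$$\nu(p,s)\equiv g(ps)\pmod{R_3},\qquad p\in R_1,\ s\in R_2.$$
For $v\in V$, the equality $T(v,p,s)=T(p,v,s)$ reads $v\,g(ps)=p\,\nu(v,s)$. For $v\in Y$ the right side is zero, so $g(R_3)\subset\fm^2$ by Lemma \ref{lem:detect}(ii). For $v\in R_1$ the right side is $p\,g(vs)$, so the $R_2$-component of $g$ vanishes by Lemma \ref{lem:R}(ii). Thus $g(R_3)\subset W$. Adding $d^0g$ gives the assertion. Its only other effect is to change $\nu$ on $V\times V$ by a map with values in $W$.

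\smallskip
Finally, let $z\in\fm^2$ and $u,v\in V$. Then $z\,\nu(u,v)\in\fm^4=0$, while $\nu(z,v)$ and $zv$ lie in $W$. Hence
$$\nu(z,uv)=T(z,u,v)=T(u,z,v)=u\,\nu(z,v)+\nu(u,zv)=0.$$
By \eqref{eq:A}, we have $\nu(\fm^2,\fm^2)=0$. Therefore $\nu\in E^1$.
\end{proof}

\begin{thm}\label{thm:Hilb}
Each of the following classes of schemes satisfies Murphy's law over $\Q$:
\begin{itemize}
\item[\rm(i)] the schemes $\cC_n$ of commutative unital algebras;
\item[\rm(ii)] the schemes of Lie algebra homomorphisms $\K^d\to\gl_n$, that is, of $d$-tuples of commuting $n\times n$ matrices;
\item[\rm(iii)] the Hilbert schemes of points $\Hilb_n(\bA^d)$.
\end{itemize}
Every singularity already occurs at a point given by a local algebra with $\fm^4=0$.
\end{thm}

\begin{proof}
By Proposition \ref{pro:key} and Lemma \ref{lem:linear}, the scheme \eqref{eq:N} is a complete family at $A$. By Lemma \ref{lem:complete} and Proposition \ref{pro:N0}, the pointed scheme $(\cC_n,A)$ is smoothly equivalent to $(X_\K,x)$. This proves (i).

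Let $d=\dim V$. Let $\mathcal U$ be the open subscheme of $\cC_n\times\bA^{nd}$ which parametrizes a product together with $d$ elements that generate the resulting algebra. It is smooth over $\cC_n$, and it contains the point given by $A$ and the $e_i$. Passing to multiplication operators identifies $\mathcal U$ with the open subscheme of commuting $d$-tuples for which $1$ is a cyclic vector. Indeed, a module over a polynomial ring with a chosen generator is the same as a quotient algebra. This proves (ii). Equivalently, $\mathcal U$ parametrizes a quotient of $\K[x_1,\dots,x_d]$ of length $n$ together with a basis whose first member is $1$. So $\mathcal U$ is smooth over $\Hilb_n(\bA^d)$, which proves (iii).
\end{proof}

\begin{rmk}
A $d$-tuple of commuting matrices is also an $\cO$-operator on $\gl_n$ with respect to the trivial representation $\K^d$. Thus Murphy's law over $\Q$ holds for $\cO$-operators even when the Lie algebra is $\gl_n$ and the representation is trivial.
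\end{rmk}

\end{document}
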